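\documentclass{amsart}

\usepackage{amssymb, fullpage, enumerate, mathtools, mathpazo, hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\DdR}{\mathbf{D}_{\dR}}
\newcommand{\BdR}{\mathbf{B}_{\dR}}
\newcommand{\Acris}{\mathbf{A}_{\mathrm{cris}}}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
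\newcommand{\et}{\text{\textup{\'et}}}
\newcommand{\plec}{\mathrm{plec}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\mathrm{ad}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
 \newtheorem{definition}[theorem]{Definition}
 \newtheorem{notation}[theorem]{Notation}
 \newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
 \newtheorem{remark}[theorem]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

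\title{The plectic comparison isomorphism for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Let $f$ be a Hilbert newform of cohomological weight over a totally real field $F$, and let $p$ be a prime which is totally split in $F$ and prime to the level. Loeffler and Zerbes conjectured that the $p$-adic comparison isomorphism matches the partial Frobenii and partial Hodge filtrations on the $f$-part of de Rham cohomology with the corresponding structures on the factors of a tensor induction. We prove their conjecture, for $F$ of any degree and with no further hypothesis on $f$ or $p$. We deduce a necessary and sufficient condition for eigenspaces of the partial Frobenii to split the plectic Hodge filtration. The main tool is a $p$-adic density theorem for eigenforms of fixed weight and varying tame level.
\end{abstract}

\maketitle

\section{Setup}

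 Throughout, $F$ is a totally real field of degree $d \ge 2$, with embeddings $\sigma_1, \dots, \sigma_d$ into $\Qbar \subset \CC$ and Galois closure $\widetilde F$. We consider a cuspidal Hilbert newform $f$ of level $\fN$ and weight $(\underline{k}+2, \underline{t})$, where $k_i \ge 0$ and $k_i + 2t_i = w$ for all $i$. Put $\mu = (\underline{k}, \underline{t})$.

 Let $p$ be any prime which is totally split in $F$ and prime to $\fN$. We identify $\CC$ with $\Qbar_p$, so that $\sigma_i$ determines a prime $\pp_i$ above $p$. Our coefficient field is a finite extension $L/\Qp$ containing the Hecke eigenvalues of $f$, with ring of integers $\cO$. The absolute Galois group of a field $K$ is written $\Gamma_K$. Frobenius elements are geometric, and $q_v$ is the norm of a prime $v$ of $F$.

 \subsection{The two realisations}

  Write $Y_U$ for the Hilbert modular variety of level $U \subset \GL_2(\widehat{\cO}_F)$, and $Y$ for the one of level $U_1(\fN)$. With $\cL_\mu$ the coefficient system of weight $\mu$, the $f$-eigenspaces
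  \[ D_p(f) = H^d_{\dR}(Y_L, \cL_\mu)[f], \qquad V_p(f) = H^d_{\et}(Y_{\Qbar}, \cL_\mu)[f] \]
  both have dimension $2^d$. They are related by the comparison isomorphism of filtered $\varphi$-modules
  \begin{equation}\label{eq:comp} D_p(f) \cong \DdR\big(V_p(f)|_{\Gamma_{\Qp}}\big). \end{equation}

 \subsection{Plectic structures}\label{sect:plectic}

  \subsubsection*{Partial filtrations} For each $i$ there is a filtration $\Fil_i^\bullet$ of $D_p(f)$ with jumps at $t_i$ and $t_i + k_i + 1$; we recall its definition in \S\ref{sect:DR}. Let $\Fil_i^+$ be its middle step, and set $\Fil^S = \bigcap_{i \in S} \Fil_i^+$ for $S \subseteq \{1, \dots, d\}$. By \cite[\S 3]{LZ}, these subspaces generate a distributive lattice, each $\Gr^S = \Fil^S / \sum_{S' \supsetneq S} \Fil^{S'}$ is a line, and $\dim \Fil^S = 2^{d - |S|}$. Moreover $\Fil^S$ lies in step $\sum_i t_i + \sum_{i \in S}(k_i + 1)$ of the Hodge filtration.

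  \subsubsection*{Partial Frobenii} Suppose that $\ell$ is totally split in $F$ and prime to $\fN$. For $\fl \mid \ell$, dividing an abelian variety by the $\fl$-part of its Frobenius kernel defines an endomorphism of $Y$ modulo $\ell$, which acts on cohomology with coefficients \cite[\S 4.6]{TX}, \cite[Appendix A]{Nek}. These endomorphisms commute with one another and with the Hecke action away from $\ell$, and their product is the Frobenius.

  For $\ell = p$ we obtain operators $\varphi_1, \dots, \varphi_d$ on $D_p(f)$. For $\ell \ne p$, we call a place $\lambda$ of $\Qbar$ above $\ell$ \emph{good}. Specialisation at $\lambda$ gives operators $\phi_{\lambda, i}$ on $V_p(f)$, attached to the primes $\fl_i = \sigma_i^{-1}(\lambda)$, with product $\Fr_\lambda$.

 \subsection{Tensor induction}

  Let $\rho_f : \Gamma_F \to \GL_2(L)$ be the Galois representation of $f$, and put $D_{\pp_i}(f) = \DdR(\rho_f|_{\Gamma_{F_{\pp_i}}})$. The plectic Galois group of Nekov\'a\v{r} and Scholl \cite{NS},
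  \[ \Gamma^{\plec} = \operatorname{Aut}_F(F \otimes \Qbar) \cong \mathfrak{S}_d \ltimes \Gamma_F^d, \]
  acts on $W_p(f) \coloneqq \rho_f^{\otimes d}$. The restriction of this action to $\Gamma_\QQ$ is the tensor induction of $\rho_f$. For $s \in \Gamma_{\widetilde F}$, let $s^{(i)} \in \Gamma^{\plec}$ act by $s$ on the $i$-th factor of $F \otimes \Qbar = \Qbar^d$ and trivially on the others. It acts on $W_p(f)$ through the $i$-th tensor factor alone.

  We shall use the following known results, for $f$ and for other newforms of level prime to $p$.
  \begin{enumerate}[(A)]
   \item The representation $\rho_f$ is odd and absolutely irreducible, and satisfies local--global compatibility at every finite place \cite{Car, Tay, Ski}. In particular it is crystalline at $\pp_i$, the filtration of $D_{\pp_i}(f)$ jumps at $t_i$ and $t_i + k_i + 1$, and the characteristic polynomial of $\varphi$ is the Hecke polynomial at $\pp_i$.
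   \item There exists a $\Gamma_\QQ$-isomorphism $\psi : V_p(f) \to W_p(f)$ \cite{BL, Nek}.
   \item The operators $\varphi_i$ and $\phi_{\lambda, i}$ are killed by the Hecke polynomials at $\pp_i$ and $\fl_i$ respectively (\cite[Appendix A]{Nek}; see also \cite[\S 1.3]{LZ}).
  \end{enumerate}
  Here the Hecke polynomial at $v$ is $X^2 - T_v X + q_v S_v$, where $S_v$ is pullback along $A \mapsto A/A[v]$. Combining any $\psi$ as in (B) with \eqref{eq:comp} gives an isomorphism of filtered $\varphi$-modules
  \[ \psi_p : D_p(f) \longrightarrow D_{\pp_1}(f) \otimes \dots \otimes D_{\pp_d}(f). \]
  Let $\varphi^{(i)}$ and $\Fil^\bullet_{(i)}$ be the operator and the filtration on the target induced by those of the $i$-th factor.

  \begin{conjecture}[Loeffler--Zerbes {\cite[Conjecture 1.1]{LZ}}]\label{conj}
   One can choose $\psi$ so that $\psi_p$ carries $\varphi_i$ to $\varphi^{(i)}$ and $\Fil_i^\bullet$ to $\Fil^\bullet_{(i)}$ for every $i$.
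  \end{conjecture}

 \subsection{Relation to earlier work}

  The conjecture is proved in \cite[\S 7]{LZ} when $d = 2$ and $f$ has trivial character, under conditions on the slopes of the Hecke roots and on coincidences between their products. For general $d$, the main theorem of that paper \cite[Theorem 2.2]{LZ} establishes one consequence of the conjecture. It says that eigenspaces of the $\varphi_i$ split the partial filtrations, provided the eigenvalues $\alpha_i$ are simple roots with $v_p(\alpha_i) < k_i + t_i$. No root satisfies this inequality when $k_i = 0$.

  Local forms of the plectic conjectures are treated in \cite{LH} and \cite{DHKZ}. The work closest to ours is that of Jiang and Pan \cite{JP}. They use partial Sen operators to construct a plectic action on locally analytic completed cohomology, localised at a strongly irreducible representation. Jiang \cite{Jia} has since constructed a multi-filtration on the corresponding de Rham period sheaves. We do not use the results of these papers, but we share with \cite{JP} the strategy of checking an identity on a dense set of regular forms. They obtain density by varying the weight. We have to keep the weight and the level at $p$ fixed, in order to control the crystalline Frobenius.

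\section{Results: statements}

 \begin{theorem}\label{thm:main}
  Conjecture \ref{conj} is true. More precisely, there is a $\Gamma_\QQ$-isomorphism $\psi : V_p(f) \to W_p(f)$ such that, for $i = 1, \dots, d$:
  \begin{enumerate}[(i)]
   \item $\psi \circ \phi_{\lambda, i} = \Fr_\lambda^{(i)} \circ \psi$ for every good place $\lambda$;
   \item $\psi_p \circ \varphi_i = \varphi^{(i)} \circ \psi_p$;
   \item $\psi_p(\Fil_i^\bullet) = \Fil^\bullet_{(i)}$.
  \end{enumerate}
  Property (i) determines $\psi$ up to a scalar.
 \end{theorem}

 The theorem includes CM forms, base-change forms, repeated Hecke roots, and $p = 2$. It also gives the intrinsic version of the conjecture, which is formulated in \cite[\S 1.4]{LZ} using the functor $\DdR^{\plec}(V) = (V \otimes \BdR^{\otimes d})^{\Gamma_{\Qp}^d}$.

 \begin{corollary}\label{cor:intrinsic}
  The action of $\Gamma_\QQ$ on $V_p(f)$ has a canonical extension to $\Gamma^{\plec}$, in which $\Fr_\lambda^{(i)}$ acts as $\phi_{\lambda, i}$ for all good $\lambda$. For this action, \eqref{eq:comp} induces an isomorphism $\DdR^{\plec}(V_p(f)) \cong D_p(f)$ respecting all partial Frobenii and partial filtrations.
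 \end{corollary}

 \begin{proof}
  Transport the action from $W_p(f)$ by $\psi$. The result is unchanged if $\psi$ is rescaled. Since $\DdR^{\plec}(W_p(f)) = \bigotimes_i D_{\pp_i}(f)$, the second assertion restates (ii) and (iii).
 \end{proof}

 We can now give the sharp form of \cite[Theorem 2.2 and Corollary 2.5]{LZ}.

 \begin{definition}\label{def:critical}
  A root $\alpha_i$ of the Hecke polynomial at $\pp_i$ is \emph{critical} if $\varphi$ acts as $\alpha_i$ on the line $\Fil^{t_i + 1} D_{\pp_i}(f)$.
 \end{definition}

 By weak admissibility, this happens exactly when $v_p(\alpha_i) = t_i + k_i + 1$ and $\rho_f|_{\Gamma_{F_{\pp_i}}}$ is a direct sum of two characters. The other root then has valuation $t_i$, so a non-critical root always exists. Weak admissibility also shows that $\varphi$ is never a scalar on $D_{\pp_i}(f)$.

 \begin{corollary}\label{cor:split}
  Let $S \subseteq \{1, \dots, d\}$, and for $i \in S$ let $\alpha_i \in L$ be any root of the Hecke polynomial at $\pp_i$. Then $E = \bigcap_{i \in S} D_p(f)^{\varphi_i = \alpha_i}$ has dimension $2^{d - |S|}$. The map
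  \[ E \longrightarrow D_p(f) \Big/ \sum_{i \in S} \Fil_i^+ \]
  is bijective if and only if no $\alpha_i$ is critical, and it then sends $E \cap \Fil^{S'}$ onto the image of $\Fil^{S'}$ for every $S'$. If a non-critical root is chosen for every $i$, then $D_p(f)$ is the direct sum, over all $S'$, of the lines $\Fil^{S'} \cap \bigcap_{i \notin S'} D_p(f)^{\varphi_i = \alpha_i}$.
 \end{corollary}

 \begin{proof}
  As $\varphi$ is not scalar, $D_{\pp_i}(f)^{\varphi = \alpha_i}$ is a line. It is complementary to $\Fil^{t_i + 1} D_{\pp_i}(f)$ precisely when $\alpha_i$ is non-critical. Take tensor products and apply Theorem \ref{thm:main}.
 \end{proof}

 \begin{remark}
  If the $2^d$ eigenvalues of $\varphi$ are distinct, then (ii) follows at once from (C). The difficulty lies in the other cases. For instance, if $T_{\pp_1}$ and $T_{\pp_2}$ both kill $f$, then neither (C) nor the relation $\varphi = \prod \varphi_i$ distinguishes $(\varphi_1, \varphi_2)$ from $(-\varphi_1, -\varphi_2)$. We shall show that both sides of (ii) are $p$-adically bounded, uniformly in the tame level (\S\ref{sect:bounds}), and that the forms with distinct eigenvalues span a dense subspace (\S\ref{sect:density}). Parts (i) and (ii) follow in \S\ref{sect:frob}. Part (iii) is deduced from (ii) in \S\ref{sect:fil}. Primes $p$ which are not totally split lie outside Conjecture \ref{conj}, and we prove nothing about them.
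 \end{remark}

\section{The tower of tame levels}\label{sect:tower}

 \subsection{Conventions}\label{sect:conv}

  Twisting $f$ by a power of the norm adds one integer $a$ to all the $t_i$. It replaces $\rho_f$ by $\rho_f(-a)$, shifts each partial filtration by $a$, and multiplies each partial Frobenius in characteristic $\ell$ by $\ell^a$. So we may assume that all $t_i \ge 0$. We may also enlarge $L$, since the conditions on $\psi$ are linear.

  For $U$ sufficiently small, $Y_U$ has a finite \'etale cover $\cM_U$, with group $\cO_{F,+}^\times / (U \cap \cO_F^\times)^2$, which is a fine moduli space of polarised abelian varieties $A$ with real multiplication \cite[\S 2]{TX}. In each realisation the relative $H^1$ of $A$ decomposes as $\bigoplus_i \cH_i$, and $\cL_\mu$ is the descent of $\bigotimes_i \operatorname{Sym}^{k_i} \cH_i \otimes (\det \cH_i)^{t_i}$.

  Let $\cK_U$ be the Kuga--Sato variety $A^{dw}$ over $\cM_U$. Then $\cL_\mu[-dw]$ is a summand of the derived pushforward of the constant sheaf along $\cK_U \to Y_U$, cut out by a linear combination of endomorphisms of $\cK_U$. As usual, \eqref{eq:comp} is obtained from the comparison theorem for $\cK_U$; the various constructions of the latter agree \cite{Niz}. We identify de Rham, rigid and log-crystalline cohomology in the standard functorial way, and use whichever is convenient to compute $\varphi_i$.

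  \begin{lemma}\label{lem:image}
   Let $g$ be a newform of weight $\mu$ and level prime to $p$. The Zariski closure of the projective image of $\rho_g$ is $\PGL_2$ or the normaliser of a maximal torus. It is unchanged by restriction to $\widetilde F$ or to $F(\mu_{p^\infty})$. If $g$ has CM by $K$, then $K \not\subset F(\mu_{p^\infty})$.
  \end{lemma}

  \begin{proof}
   The closure is irreducible, and it is infinite because the Hodge--Tate weights are distinct. This leaves the two groups listed. In both, the identity component is the derived group, so it survives restriction to finite and to abelian extensions. In the second case $g$ has CM, and the component group cuts out the totally imaginary field $K$, which is not contained in $\widetilde F$. The character of $K/F$ occurs in $\End(\rho_g)$, so it is crystalline, hence unramified, above $p$. But $F(\mu_{p^\infty})/F$ is totally ramified above $p$.
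  \end{proof}

 \subsection{Lattices and Hecke operators}

  Let $\Sigma$ be a finite set of primes of $F$ not dividing $\fN$. We require it to contain the primes above $p$, and those above one further totally split prime $\ell_0$. Choose a large integer $N_0$ prime to $\Sigma$, so that $U^0 = U_1(\fN) \cap U(N_0)$ is sufficiently small.

  Let $\cU$ be the set of open subgroups $U = \prod U_v$ of $U^0$ which contain the scalars of $U^0$ and are maximal at every $v \in \Sigma$. For $U' \subset U$ in $\cU$, the map $Y_{U'} \to Y_U$ is finite \'etale with fibre $U/U'$, and $\cM_{U'}$ and $\cK_{U'}$ are the pullbacks of $\cM_U$ and $\cK_U$. \'Etale cohomology will always be geometric, and $\cL_\cO$ denotes the natural lattice in $\cL_\mu$.

  \begin{notation}
   Let $H_U \subset H^d(Y_U, \cL_\mu)$ be the part of the cuspidal cohomology having the same central character as $f$. Let $\Lambda_U \subset \Lambda_U'$ be the intersections of $H_U$ with the images of $H^d_c(Y_U, \cL_\cO)$ and $H^d(Y_U, \cL_\cO)$ respectively. Write $H$, $\Lambda$, $\Lambda'$ for the direct limits over $U \in \cU$.
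  \end{notation}

  After extension of scalars, $H$ is the direct sum of eigenspaces $H[g]$, where $g$ runs over certain newforms, including $f$, with $\det \rho_g = \det \rho_f$. Each $H[g]$ is a sum of copies of $V_p(g)$. This is compatible with Galois and with the partial Frobenii, because they commute with the Hecke action.

  For $s \in \cO[[\Gamma_F]]$, let $T(s)$ act on $H[g]$ by $\tr \rho_g(s)$. Let $\TT$ be the $\cO$-algebra generated by these operators, and $\TT_U$ its image in $\End(H_U)$. By Chebotarev's theorem, $\TT_U$ is generated by the $T_v = T(\Fr_v)$ for $v$ outside any sufficiently large finite set. Hence $\TT$ preserves each $\Lambda_U$. We write $a(g)$ for the eigenvalue of $a \in \TT[1/p]$ on $H[g]$.

  The interior cohomology of $Y_U$ is the sum of its cuspidal part and a part coming from one-dimensional automorphic representations \cite{Har}. For $v \mid \ell_0$, the operator $T_v^2 - (q_v + 1)^2 S_v$ kills the second part. It is invertible on the first, by genericity. Moreover only finitely many central characters occur in the tower. Multiplying this operator by a suitable fixed polynomial in the central Hecke operators, we therefore get maps
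  \[ \kappa : H^d_c(Y_U, \cL_\cO) \longrightarrow \Lambda_U \]
  whose images span $H_U$. They commute with change of level, Hecke operators and partial Frobenii.

 \subsection{A uniform vanishing result}

  Let $\fl_1, \dots, \fl_d$ be the primes above $\ell_0$. Fix a place of $\Qbar$ above $\ell_0$, let $\phi_i$ be the partial Frobenius at $\fl_i$, and put
  \[ \eta = \prod_{i = 1}^d \left(\phi_i^2 - \ell_0^2 S_{\fl_i}\right). \]
  The next proposition is an elementary substitute for the vanishing theorems of \cite{CT}. It needs no residual hypothesis.

  \begin{proposition}\label{prop:vanish}
   Let $U \in \cU$. Let $\cF$ be the lisse sheaf on $Y_U$ given by a continuous representation of $U$ on a finitely generated $\cO$-module, trivial on $U \cap F^\times$ and on the factors above $\ell_0$. Then $\eta$ kills $H^j_c(Y_U, \cF)$ for $j > d$. On cuspidal cohomology with coefficients in $\cL_\mu$ or its dual, $\eta$ is invertible.
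  \end{proposition}

  \begin{proof}
   The maps $\phi_i$ and $S_{\fl_i}$ act equivariantly on the prime-to-$\ell_0$ tower, so they act on cohomology functorially in $\cF$. Since smooth toroidal compactifications exist at $\ell_0$, we may compute on the special fibre. Let $Y^*$ be its minimal compactification, to which these maps extend \cite{Wu}, and extend $\cF$ by zero to $Y^*$.

   Let $Z_i$ be the zero locus of the partial Hasse invariant at $\fl_i$. It is a smooth divisor, disjoint from the cusps, and stable under all our maps. Put $Y_i = Y^* - (Z_1 \cup \dots \cup Z_i)$. Then $Y_d$ is affine, so $H^j(Y_d, \cF) = 0$ for $j > d$. There are exact Gysin sequences
   \[ H^{j - 2}(Z_i \cap Y_{i - 1}, \cF(-1)) \xrightarrow{\ \mathrm{Gys}\ } H^j(Y_{i - 1}, \cF) \longrightarrow H^j(Y_i, \cF). \]
   The map $\phi_i$ replaces $A[\fl_i^\infty]$ by its Frobenius twist, and so raises the $i$-th Hasse invariant to the power $\ell_0$. Thus $\phi_i^* Z_i = \ell_0 Z_i$, and $\phi_i \circ \mathrm{Gys} = \ell_0 \, \mathrm{Gys} \circ \phi_i$. On $Z_i$ the group $A[\fl_i^\infty]$ is supersingular, so the kernel of the square of its Frobenius is $A[\fl_i]$; that is, $\phi_i^2 = S_{\fl_i}$ there. Hence the $i$-th factor of $\eta$ kills the image of the $i$-th Gysin map. The first assertion follows by descending induction on $i$.

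   By (C), the eigenvalues of the $i$-th factor on a cuspidal eigenspace have the form $\alpha(\alpha - \ell_0 \beta)$, where $\alpha, \beta$ are the Hecke roots at $\fl_i$ in some order. They are non-zero by genericity.
  \end{proof}

  \begin{corollary}\label{cor:trace}
   Let $U' \subset U$ lie in $\cU$, and let $\cF$ be $\cL_\cO$ or its dual. Then $\eta$ kills the cokernel of the trace map $\tr : H^d_c(Y_{U'}, \cF) \to H^d_c(Y_U, \cF)$. If $U'$ is normal and $U/U'$ is cyclic with generator $\delta$, then $\eta \ker(\tr) \subset (\delta - 1) H^d_c(Y_{U'}, \cF)$.
  \end{corollary}

  \begin{proof}
   Tensor $\cF$ with the sequence $0 \to I \to \cO[U/U'] \to \cO \to 0$, and in the cyclic case also with $0 \to \cO \to \cO[U/U'] \xrightarrow{\delta - 1} I \to 0$. In the resulting long exact sequences, $\eta$ kills the terms of degree $d + 1$.
  \end{proof}

  \begin{corollary}\label{cor:sep}
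   We have $\bigcap_m p^m \Lambda' = 0$.
  \end{corollary}

  \begin{proof}
   Suppose that $x \in H_U$ lies in the intersection, and let $y \in H^d_c(Y_U, \cL_\cO^\vee)$. For each $m$ we have $x \in p^m \Lambda'_{U'}$ for some $U'$. Since $\eta y$ is a trace from level $U'$, the Poincar\'e pairing $\langle x, \eta y \rangle$ is divisible by $p^m$. So this pairing vanishes. The span of the classes $\eta y$ contains the cuspidal cohomology, and therefore $x = 0$.
  \end{proof}

\section{Proof of Theorem \ref{thm:main}, I: bounds for Frobenius}\label{sect:bounds}

 In this section $\nu$ denotes a $\Qp$-linear form on $\BdR$ which is continuous on each of the Fr\'echet spaces $\Fil^{-b} \BdR$. By the Hahn--Banach theorem, such forms separate points. Let $V$ be a de Rham representation of $\Gamma_{\Qp}$ and $\beta$ a linear endomorphism of $\DdR(V)$. We define $\beta_\nu \in \End(V)$ as the composite
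 \[ V \subset V \otimes \BdR = \DdR(V) \otimes \BdR \xrightarrow{\ \beta \otimes 1\ } \DdR(V) \otimes \BdR = V \otimes \BdR \xrightarrow{\ 1 \otimes \nu\ } V. \]
 The operators $\beta_\nu$, for varying $\nu$, determine $\beta$.

 \subsection{The Galois side}

  \begin{proposition}\label{prop:measure}
   Given $\nu$ and $h \ge 0$, there is an element $\Phi_\nu \in \Zp[[\Gamma_{\Qp}]][1/p]$ which acts as $\varphi_\nu$ on every crystalline representation whose filtration jumps lie in $[0, h]$.
  \end{proposition}

  \begin{proof}
   We first find a constant $c$ such that $p^c \varphi_\nu$ preserves every stable lattice $M$ in every such representation $V$. Let $\pi = [\varepsilon] - 1 \in \Ainf$, a uniformiser of $\BdR^+$. By \cite[\S\S II--III]{Ber}, the Wach module $N \subset \Ainf \otimes M$ has the following properties. It is free over $\Zp[[\pi]]$ of rank $\dim V$, it is stable under $\varphi$ and Galois, and Galois acts trivially on $N/\pi N$. Its $\Ainf$-span contains $\pi^h \Ainf \otimes M$. Finally, $\DdR(V)$ lies in $\Qp[[\pi]] \otimes_{\Zp[[\pi]]} N$, and maps isomorphically and $\varphi$-equivariantly onto $(N/\pi N)[1/p]$.

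   Fix a basis of $N$. Let $\mathsf{M} = \sum_j \mathsf{M}_j \pi^j$, with $\mathsf{M}_0 = 1$, be the matrix of the basis of $\DdR(V)$ having the same reduction. Let $\gamma$ have cyclotomic character $1 + p$, and let $\mathsf{G} \equiv 1 \bmod \pi$ be its matrix on $N$. The equation $\mathsf{G}\,\gamma(\mathsf{M}) = \mathsf{M}$ expresses $(1 - (1 + p)^j) \mathsf{M}_j$ in terms of $\mathsf{M}_0, \dots, \mathsf{M}_{j - 1}$ and integral matrices. So the coefficient of $\pi^j$ in $\mathsf{M}$, and hence in $\mathsf{M}^{-1}$, has denominator bounded in terms of $j$ alone.

   In the basis of $N$, the operator $\varphi \otimes 1$ has matrix $\mathsf{M} \mathsf{P} \mathsf{M}^{-1}$, where $\mathsf{P}$ is the integral matrix of $\varphi$ on $N/\pi N$. Its entries in a basis of $M$ therefore lie in a set $\pi^{-h} \sum_{j \ge 0} p^{-c_j} \pi^j \Ainf$, with constants $c_j$ independent of $M$. This set is bounded in $\Fil^{-h} \BdR$, so $\nu$ is bounded on it. This gives $c$.

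   Now let $E_V$ be the image of $\Zp[[\Gamma_{\Qp}]]$ in $\End(V)$. Under left multiplication it is a lattice in a subrepresentation of $V^{\oplus \dim V}$, so $a = p^c \varphi_\nu(1)$ lies in $E_V$. For $x \in V$, the map $E_V \to V$, $e \mapsto ex$, is equivariant and hence commutes with $\varphi_\nu$. Thus $ax = p^c \varphi_\nu(x)$. So the elements of $\Zp[[\Gamma_{\Qp}]]$ acting on $V$ as $p^c \varphi_\nu$ form a non-empty closed set. Taking direct sums shows that these sets have the finite intersection property, and we conclude by compactness.
  \end{proof}

  From now on we take $h = w + 1$. Fix a form $\nu_0$ with $\nu_0(1) = 1$. For $v \in \Sigma$, put $s_v = \Fr_v$ if $v \nmid p$, and $s_v = \Phi_{\nu_0} \in \Zp[[\Gamma_{F_v}]][1/p]$ if $v \mid p$. In the second case, the trace of $s_v$ on a crystalline representation as above equals the trace of $\varphi$. This remains true for traces over $L$ or over the dual numbers $L[\epsilon]$. By (A), we therefore have
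  \begin{equation}\label{eq:Tv} T_v = T(s_v) \in \TT[1/p] \quad \text{for all } v \in \Sigma. \end{equation}

 \subsection{The geometric side}

  The partial Frobenius $\varphi_i$ acts on $\DdR(H_U)$, compatibly with change of level. So $(\varphi_i)_\nu$ is an endomorphism of $H$.

  \begin{proposition}\label{prop:bounded}
   For each $\nu$ and $i$, there is a constant $c$ with $p^c (\varphi_i)_\nu \Lambda \subset \Lambda'$.
  \end{proposition}

  \begin{proof}
   Put $m = d + dw$ and $n = \dim \cK_U$; neither depends on $U$. After an unramified base extension, the integral model of $\cK_U$ at $p$ has a smooth projective compactification $\overline{\cK}$, whose boundary is a relative normal crossings divisor \cite{Lan}.

   The crystalline period map of $\overline{\cK}$ is defined integrally \cite{Bei}: modulo torsion, it sends $H^*_{\mathrm{cris}} \otimes \Acris$ into $H^*_{\et}(\overline{\cK}, \Zp) \otimes \Acris$. It multiplies the Poincar\'e pairing by $t^n$, where $t = \log[\varepsilon]$, and both lattices are self-dual. Hence $t^n$ times its inverse is also integral.

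   The isogeny defining $\varphi_i$ gives an endomorphism of the special fibre of $\cK_U$. Let $Z$ be the closure of its graph in the special fibre of $\overline{\cK} \times \overline{\cK}$. The class $(n - 1)!\,[Z] = \pm c_n(\cO_Z)$ is integral in crystalline cohomology. Transported to \'etale cohomology, the correspondence $[Z]$ therefore sends $H^m_{\et}(\overline{\cK}, \cO)$ into the image of
   \[ H^m_{\et}(\overline{\cK}, \cO) \otimes \frac{1}{(n - 1)!\, t^n} \Acris. \]
   The second factor is a bounded set which does not depend on $U$. So $[Z]_\nu$ has denominator bounded independently of $U$. The part of $Z$ lying over the open variety in the first factor is exactly the graph, so restriction from $\overline{\cK}$ to $\cK_U$ intertwines $[Z]$ with the partial Frobenius.

   Finally, the inclusion and projection of the summand $\cL_\mu[-dw]$ in \S\ref{sect:conv} are pulled back from level $U^0$. They become integral at all levels after multiplication by a single power of $p$. Up to a fixed power of $p$, the operator $(\varphi_i)_\nu$ on $\Lambda_U$ is thus computed by the composite
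   \[ H^d_c(Y_U, \cL_\cO) \to H^m_c(\cK_U, \cO) \to H^m(\overline{\cK}, \cO) \xrightarrow{[Z]_\nu} H^m(\overline{\cK}, L) \to H^m(\cK_U, L) \to H^d(Y_U, \cL_\mu), \]
   in which every unlabelled arrow is integral.
  \end{proof}

\section{Proof of Theorem \ref{thm:main}, II: a density theorem}\label{sect:density}

 \subsection{Density: statements}

  A linear form $\Theta : H \to L$ is \emph{bounded} if $\Theta(\Lambda)$ is bounded. By \eqref{eq:Tv}, a polynomial $P \in L[X_v : v \in \Sigma]$ defines an element $P((T_v)_v)$ of $\TT[1/p]$, which we also call $P$.

  \begin{theorem}\label{thm:density}
   If $P$ is a non-zero polynomial and $\Theta$ is a bounded linear form with $\Theta \circ P = 0$, then $\Theta = 0$.
  \end{theorem}

  In other words, the eigenspaces $H[g]$ with $P(g) \ne 0$ span a $p$-adically dense subspace.

  \begin{corollary}\label{cor:density}
   Let $\Xi \in \End(H)$ satisfy $p^c \Xi \Lambda \subset \Lambda'$ for some $c$, and let $P$ be a non-zero polynomial. If $\Xi$ vanishes on $H[g]$ whenever $P(g) \ne 0$, then $\Xi = 0$.
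  \end{corollary}

  \begin{proof}
   If $\Theta'$ is a linear form bounded on $\Lambda'$, then $\Theta' \circ \Xi = 0$ by the theorem. Such forms separate points, by Corollary \ref{cor:sep} and the Hahn--Banach theorem.
  \end{proof}

  We shall reduce the theorem to a statement about first-order deformations. Let $\cc \in \Gamma_F$ be a complex conjugation, so that $T(\cc) = 0$.

  \begin{proposition}\label{prop:first}
   Let $g$ be a newform occurring in $H$. Suppose we are in one of the following cases.
   \begin{enumerate}[(a)]
    \item $P$ is a polynomial with $P(g) = 0$, some $\frac{\partial P}{\partial X_v}(g)$ is non-zero, and $\rho_g(\Fr_v)$ is non-scalar for every $v \in \Sigma$ prime to $p$.
    \item $P = T(\Fr_v \cc)$, where $v \in \Sigma$ is prime to $p$ and $\rho_g(\Fr_v)$ is scalar (so again $P(g) = 0$).
   \end{enumerate}
   Then every bounded form $\Theta$ with $\Theta \circ P = 0$ vanishes on $H[g]$.
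  \end{proposition}

  \begin{proof}[Proof of Theorem \ref{thm:density}, given the proposition]
   Suppose that $\Theta \ne 0$. Its \emph{support} is the set of $g$ such that $\Theta$ is non-zero on $H[g]$. Let $v \in \Sigma$ be prime to $p$. If $\rho_g(\Fr_v)$ were scalar throughout the support, then $\Theta \circ T(\Fr_v \cc)$ would vanish, and case (b) would give $\Theta = 0$. So for some $s \in \Gamma_F$ the bounded form
   \[ \Theta \circ \big(2 T(\Fr_v s) - T(\Fr_v) T(s)\big) \]
   is non-zero. It is still killed by $P$, and $\rho_g(\Fr_v)$ is non-scalar on its support. Making this replacement for each $v$ in turn, we may assume that the last condition of (a) holds on the whole support.

   Now take $P \ne 0$ of least degree with $\Theta \circ P = 0$. It is not constant, so it has a non-zero partial derivative $P'$, and $\Theta \circ P' \ne 0$ by minimality. Hence some $g$ in the support has $P'(g) \ne 0$ and $P(g) = 0$. This contradicts case (a).
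  \end{proof}

  The rest of this section proves Proposition \ref{prop:first}. We use Taylor--Wiles primes \cite{TW}. As in \cite{Pan} and \cite{NT}, they are chosen using a representation in characteristic zero, and bounded powers of $p$ are allowed as error terms.

 \subsection{Choice of auxiliary primes}

  Enlarge $L$ so that $\rho = \rho_g$ takes values in $\GL_2(\cO)$, and let $\ad$ be its trace-zero adjoint representation over $L$. Fix $U \in \cU$ with $H_U[g] \ne 0$; we shall show that $\Theta$ vanishes on $H_U[g]$. Let $\Sigma' \supset \Sigma$ be a finite set of primes outside which $U$ is maximal. Let $F_{\Sigma'}$ be the maximal extension of $F$ unramified outside $\Sigma'$ and infinity. After scaling, we may assume that $\Theta(\Lambda) \subset \cO$, and that in case (a), $P$ is a polynomial over $\cO$ in operators $T(p^c s_v)$ with $p^c s_v$ integral.

  For a cocycle $b$ with values in $\ad$, put $\dot\rho_b(s) = b(s) \rho(s)$, and extend this linearly to the completed group ring. Thus $\rho + \epsilon \dot\rho_b$ is the deformation attached to $b$. Define a linear form $dP$ on $\bigoplus_{v \in \Sigma'} H^1_{\mathrm f}(F_v, \ad)$ by
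  \[ dP\big((b_v)\big) = \sum_{v \in \Sigma} \frac{\partial P}{\partial X_v}(g) \, \tr \dot\rho_{b_v}(s_v) \quad \text{in case (a)}, \qquad dP\big((b_v)\big) = \tr\big(\dot\rho_{b_v}(\Fr_v) \rho(\cc)\big) \quad \text{in case (b)}. \]

  This form is non-zero. Indeed, at $v \in \Sigma$ we can deform $\rho(\Fr_v)$, or the crystalline Frobenius if $v \mid p$, by a factor $1 + \epsilon B$ with $B$ any matrix of trace zero. For $v \mid p$ this uses that an extension of admissible filtered $\varphi$-modules is admissible. Now the trace pairing of a non-scalar matrix with trace-zero matrices is not identically zero. We apply this to the Frobenius matrices in case (a), and to $\rho(\cc)$ in case (b).

  \begin{lemma}\label{lem:xi}
   There are a cocycle $\xi$ on $\Gal(F_{\Sigma'}/F)$ with values in $\ad(1)$, and an element $\gamma \in \Gamma_{F(\mu_{p^\infty})}$, such that:
   \begin{enumerate}[(1)]
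    \item $dP((b_v)) = \sum_{v \in \Sigma'} \langle b_v, \xi \rangle_v$, where $\langle\ ,\ \rangle_v$ is the local Tate pairing;
    \item $\rho(\gamma)$ has distinct eigenvalues, and $\tr(\xi(\gamma) \rho(\gamma)) \ne 0$.
   \end{enumerate}
  \end{lemma}

  \begin{proof}
   Newton and Thorne prove that $H^1_{\mathrm f}(F, \ad) = 0$ for every cuspidal Hilbert eigenform of regular algebraic weight, unless it has CM by a subfield of $F(\mu_{p^\infty})$ \cite[Theorem 5.4]{NT}. Lemma \ref{lem:image} excludes this exception. So the image of $H^1(F_{\Sigma'}/F, \ad)$ in $\bigoplus_{v \in \Sigma'} H^1(F_v, \ad)$ meets $\bigoplus_v H^1_{\mathrm f}$ trivially, and $dP$ extends to a linear form vanishing on that image. By Poitou--Tate duality, the extension is given by a global class $\xi$. This proves (1). The class is non-zero because $dP \ne 0$.

   Put $G = \Gamma_{F(\mu_{p^\infty})}$. By Lemma \ref{lem:image}, $\rho|_G$ is absolutely irreducible. So $\ad^G = 0$, and $\xi|_G$ is not a coboundary. Suppose that $\tr \dot\rho_\xi$ vanished on $L[G]$. For $x \in \ker(\rho|_{L[G]})$ and any $y \in L[G]$, we would have $\tr(\dot\rho_\xi(x) \rho(y)) = \tr \dot\rho_\xi(xy) = 0$. Then $\dot\rho_\xi$ would factor through a derivation of $M_2(L)$. Every such derivation is inner, which is a contradiction.

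   Thus $\tr(\xi \rho)$ is a non-zero regular function on the Zariski closure of the image of $G$ in $\ad \rtimes \GL_2$. By Lemma \ref{lem:image}, having distinct eigenvalues is a dense open condition on every component of this closure. This gives (2).
  \end{proof}

  Scaling $P$ and $\xi$ together, we assume that $\xi$ is integral and that its integral class is trivial at the real places. By Chebotarev's theorem we can choose primes $\qq_n \notin \Sigma'$, of norm $q_n \equiv 1 \bmod p^n$, with Frobenius elements $\Fr_n \in \Gamma_F$ which converge to $\gamma$ in $\Gal(F_{\Sigma'}/F)$. Let $\tau_n$ be an element of the corresponding inertia group which generates its tame quotient.

  Let $U_{0,n} \subset U$ be the subgroup of Iwahori level at $\qq_n$. Let $\Delta_n$ be the quotient of $(\cO_F/\qq_n)^\times$ of order $p^n$, and $U_n$ the kernel of the map $U_{0,n} \to \Delta_n$ given by the ratio of the diagonal entries. Both $U_{0,n}$ and $U_n$ belong to $\cU$. Write $\TT_n = \TT_{U_n}$, and let $I_n$ be the kernel of $g : \TT_n \to \cO$. This ideal contains $P$ and the element
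  \[ z_n = T(\tau_n \Fr_n) - T(\Fr_n). \]
  A sequence of elements of $\cO/p^n$ will be said to converge to an element of $\cO$ if some, and hence any, sequence of lifts does.

 \subsection{A reciprocity argument}

  \begin{lemma}\label{lem:recip}
   Let $\theta_n : I_n/I_n^2 \to \cO/p^n$ be $\cO$-linear maps with $\theta_n(P) = 0$. Then $\theta_n(z_n)$ tends to $0$ along a subsequence.
  \end{lemma}

  \begin{proof}
   Extend $\theta_n$ to a derivation of $\TT_n = \cO \oplus I_n$ which vanishes on $\cO$.

   \emph{Construction of cocycles.} We use a form of Wiles's argument with pseudo-representations \cite{Wil}. For $x_1, x_2, x_1', x_2' \in \cO[\Gamma_F]$, consider the matrix
   \[ \mathsf{M}(s) = \Big( T\big((1 + \cc)\, x_j\, s\, x_k'\big) \Big)_{j,k} \in M_2(\TT_n). \]
   For each form $g'$ in $H_{U_n}$, the matrix $\rho_{g'}(1 + \cc)$ has rank one. So $\mathsf{M}(s)(g') = \mathsf{X}_{g'} \rho_{g'}(s) \mathsf{Y}_{g'}$ for some matrices $\mathsf{X}_{g'}, \mathsf{Y}_{g'}$ independent of $s$. As $\rho$ is absolutely irreducible, we can choose the $x_j, x_k'$, independently of $n$, so that $\mathsf{X}_g$ and $\mathsf{Y}_g$ are non-zero scalars. Put $r = \det \mathsf{M}(1)$ and $\mathsf{R}(s) = \operatorname{adj}(\mathsf{M}(1))\, \mathsf{M}(s)$. Evaluating at each $g'$, we find
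   \[ \mathsf{R}(s) \mathsf{R}(s') = r\, \mathsf{R}(ss'), \qquad \tr \mathsf{R}(s) = r\, T(s), \qquad \mathsf{R}(s)(g) = r_0 \rho(s), \]
   where $r_0 = r(g)$ is non-zero and independent of $n$. Define
   \[ \dot\rho_n(s) = 2 r_0 \big( \theta_n(\mathsf{R}(s)) - \theta_n(r) \rho(s) \big) \in M_2(\cO/p^n). \]
   Applying $\theta_n$ to the first two identities gives
   \begin{equation}\label{eq:deriv}
    \dot\rho_n(ss') = \dot\rho_n(s) \rho(s') + \rho(s) \dot\rho_n(s'), \qquad \tr \dot\rho_n(s) = 2 r_0^2\, \theta_n(T(s)).
   \end{equation}
   So $b_n = \dot\rho_n \rho^{-1}$ is a cocycle. It has trace zero, because $T(s)^2 - T(s^2) = 2 \det \rho(s)$ lies in $\cO$; the factor $2$ in $\dot\rho_n$ was included for this purpose. Any element of $\cO[[\Gamma_F]]$ which kills all the $\rho_{g'}$ also kills $\rho + \epsilon \dot\rho_n$. In particular $b_n$ is unramified outside $\Sigma' \cup \{\qq_n\}$.

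   \emph{Local limits.} A local Galois group has only finitely many continuous cocycles with values in a given finite module. Passing to a subsequence, we may therefore assume that for each $v \in \Sigma'$ the restrictions $b_n|_{\Gamma_{F_v}}$ converge uniformly to a cocycle $b_v$. We may also assume that $b_n(\tau_n)$ converges to a matrix $B$.

   We claim that $b_v \in H^1_{\mathrm f}(F_v, \ad)$. For $v \nmid p$, local--global compatibility and genericity give $H^0(F_v, \ad(1)) = 0$, so $H^1_{\mathrm f} = H^1$. Let $v \mid p$. For each $a$, the reduction of $\rho + \epsilon \dot\rho_{b_v}$ modulo $p^a$ is a module over the image of $\cO[[\Gamma_{F_v}]]$ in $\prod_{g'} \End(\rho_{g'})$, for some $n$. It is therefore a quotient of a lattice in a crystalline representation with jumps in $[0, h]$. A lattice all of whose reductions have this property is crystalline \cite{Liu}. This proves the claim.

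   By \eqref{eq:deriv} and the Leibniz rule, $dP((b_v)) = \lim 2 r_0^2\, \theta_n(P) = 0$. In case (b) we have used here that $\rho(\Fr_v)$ is scalar and $\tr \dot\rho_n(\cc) = 0$.

   \emph{Reciprocity.} The local invariants of $b_n \cup \xi$ sum to zero in $\cO/p^n$. The contribution of $\Sigma'$ tends to $dP((b_v)) = 0$, by Lemma \ref{lem:xi}. Hence $\langle b_n, \xi \rangle_{\qq_n}$ tends to $0$. Since $\xi$ and $\ad$ are unramified at $\qq_n$, and $q_n \equiv 1 \bmod p^n$, this pairing is a unit times $\tr(b_n(\tau_n) \xi(\Fr_n))$. So $\tr(B\, \xi(\gamma)) = 0$.

   The congruence on $q_n$ also implies that $b_n(\tau_n)$ commutes with $\rho(\Fr_n)$. Thus $B$ is a trace-zero matrix commuting with $\rho(\gamma)$, and so it is a multiple of $2\rho(\gamma) - \tr \rho(\gamma)$. Lemma \ref{lem:xi}(2) now forces $B = 0$. Finally, \eqref{eq:deriv} gives $2 r_0^2\, \theta_n(z_n) = \tr(b_n(\tau_n) \rho(\Fr_n))$, which tends to $0$.
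  \end{proof}

 \subsection{Construction of derivations}

  We now produce maps $\theta_n$ from the linear form $\Theta$. This requires two operators at level $U_n$.

  At $\qq_n$, a form in $H_{U_n}$ is a tame principal series or a twist of the Steinberg representation, and its $U_n$-invariants embed in its Jacquet module. Local--global compatibility then gives the usual Taylor--Wiles relations. Namely, let $\mathsf{A}$ be the Hecke operator $U_{\qq_n}$ for the uniformiser corresponding to $\Fr_n$, let $\delta$ be the generator of $\Delta_n$ corresponding to $\tau_n$, and put $\mathsf{B} = T(\Fr_n) - \mathsf{A}$. These operators commute, and on $H_{U_n}$ we have
  \[ \mathsf{A} \mathsf{B} = \det \rho(\Fr_n), \qquad T(\tau_n \Fr_n) = \mathsf{A} \delta + \mathsf{B} \delta^{-1}. \]
  The operator $\mathsf{C} = \mathsf{A} - \mathsf{B} \delta^{-1}$ preserves $\Lambda_{U_n}$, commutes with $\TT_n$, and satisfies
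  \begin{equation}\label{eq:C}
   z_n = (\delta - 1) \mathsf{C}, \qquad \mathsf{C}^2 x = \disc(\rho(\Fr_n))\, x \quad \text{for } x \in H_U[g],
  \end{equation}
  where $\disc = \tr^2 - 4 \det$.

  Next, fix $e \in \TT$ with $e(g) \ne 0$ which kills all the other eigenspaces in $H_U$. Put
  \[ e_n = e \cdot \big( q_n T(\Fr_n)^2 - (q_n + 1)^2 \det \rho(\Fr_n) \big). \]
  The second factor kills the forms in $H_{U_{0,n}}$ which are new at $\qq_n$. Therefore
  \begin{equation}\label{eq:e}
   e_n I_n H_{U_{0,n}} = 0, \qquad \lim e_n(g) = e(g) \disc \rho(\gamma) \ne 0.
  \end{equation}

  \begin{proof}[Proof of Proposition \ref{prop:first}]
   Let $\tilde x \in H^d_c(Y_U, \cL_\cO)$ satisfy $T_v \tilde x = T_v(g) \tilde x$ for all $v \notin \Sigma'$, and put $x = \eta^2 \kappa(\tilde x)$. Such elements $x$ span $H_U[g]$, since $\eta$ is invertible there. So it suffices to show that $\Theta(x) = 0$.

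   Pull $\tilde x$ back to level $U_{0,n}$. By Corollary \ref{cor:trace}, there is $y \in H^d_c(Y_{U_n}, \cL_\cO)$ with $\tr(y) = \eta \tilde x$. We use the norm element and Kolyvagin's derivative operator,
   \[ \mathcal{N} = \sum_{j = 0}^{p^n - 1} \delta^j, \qquad \mathcal{D} = \sum_{j = 0}^{p^n - 1} j \delta^j, \qquad (\delta - 1) \mathcal{D} = p^n - \mathcal{N}. \]
   Set $u = e_n \eta \mathcal{D} \kappa(y) \in \Lambda_{U_n}$. All congruences below are modulo $p^n \Lambda_{U_n}$. First,
   \begin{equation}\label{eq:u} (\delta - 1) u \equiv -e_n \eta\, \mathcal{N} \kappa(y) = -e_n(g)\, x. \end{equation}

   Secondly, we claim that $I_n^2 u \equiv 0$. Let $a \in I_n$, and lift it to a polynomial $\tilde a$ over $\cO$ in the $T_v$ with $v \notin \Sigma' \cup \{\qq_n\}$. Then $\tr(\tilde a y) = \eta \tilde a \tilde x = 0$. By Corollary \ref{cor:trace}, $\eta \tilde a y = (\delta - 1) y'$ for some integral class $y'$. Hence $a u \equiv -e_n \mathcal{N} \kappa(y')$. As $\mathcal{N} \kappa(y')$ lies in $H_{U_{0,n}}$, the right side is killed by $I_n$, by \eqref{eq:e}. This proves the claim.

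   It follows that $\theta_n(a) = \Theta(a \mathsf{C} u) \bmod p^n$ defines a linear map $I_n/I_n^2 \to \cO/p^n$. It kills $P$, because $\Theta \circ P = 0$. By \eqref{eq:C} and \eqref{eq:u},
   \[ \theta_n(z_n) = \Theta\big(\mathsf{C}^2 (\delta - 1) u\big) = -e_n(g) \disc(\rho(\Fr_n))\, \Theta(x) \quad \text{in } \cO/p^n. \]
   This converges to $-e(g) \disc(\rho(\gamma))^2\, \Theta(x)$. Lemma \ref{lem:recip} shows that the limit is zero, so $\Theta(x) = 0$.
  \end{proof}

\section{Proof of Theorem \ref{thm:main}, III: the partial Frobenii}\label{sect:frob}

 \subsection{Regular forms}

  Let $\ell$ be a totally split prime, possibly $p$, whose prime factors $\fl_i$ lie in $\Sigma$. We call a form $g$ in $H$ \emph{regular at $\ell$} if the $2^d$ products obtained by choosing one of the two Hecke roots at each $\fl_i$ are distinct. The product of the two roots at $\fl_i$ is a non-zero constant independent of $g$. So regularity is the non-vanishing of a discriminant $P_\ell \in L[X_{\fl_1}, \dots, X_{\fl_d}]$. This polynomial is non-zero, as one sees by choosing one root at each $\fl_i$ generically.

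  The following observation appears for $d = 2$ in \cite[\S 7.1]{LZ}.

  \begin{lemma}\label{lem:regular}
   Suppose that $g$ is regular at $\ell$. Then every $\Gamma_\QQ$-isomorphism $V_p(g) \to W_p(g)$ satisfies Theorem \ref{thm:main}(i) at the places above $\ell$ if $\ell \ne p$, and satisfies Theorem \ref{thm:main}(ii) if $\ell = p$.
  \end{lemma}

  \begin{proof}
   The total Frobenius has distinct eigenvalues, so the partial Frobenii preserve its eigenlines. By (C), they act on each line by Hecke roots whose product is the given eigenvalue. Regularity determines these roots uniquely. The same description applies on the tensor product.
  \end{proof}

 \subsection{Proof of (i)}

  We use a Cayley--Hamilton argument in the style of \cite{BLR} and \cite{Nek}. Let $\mathcal{R}$ be the free associative $L$-algebra on symbols $[s]$ for $s \in \Gamma_\QQ$, and $[\lambda, i]$ for $\lambda$ good. It acts on $V_p(f)$ through $s$ and $\phi_{\lambda, i}$, and on $W_p(f)$ through $s$ and $\Fr_\lambda^{(i)}$. By Lemma \ref{lem:image}, $\rho_f|_{\Gamma_{\widetilde F}}$ is absolutely irreducible. The $\Fr_\lambda$ are dense in its image, so $\mathcal{R} \to \End(W_p(f))$ is surjective. Let $\mathcal{J}$ be the kernel.

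  Fix $x \in \mathcal{R}$, and form the tower of \S\ref{sect:tower} with $\Sigma$ containing the primes above all the residue characteristics which occur in $x$. Then $x$ acts on $H$ with bounded denominators, and it also acts on $W_p(g)$ for every $g$ in $H$. The trace of an element of $\mathfrak{S}_d \ltimes \Gamma_F^d$ on $W_p(g)$ is a product of traces $\tr \rho_g(s)$, one for each cycle of the permutation, with elements $s$ independent of $g$. By Newton's identities, there is thus a polynomial $\chi_x$ over $\TT[1/p]$ which specialises at each $g$ to the characteristic polynomial of $x$ on $W_p(g)$.

  By (B), Lemma \ref{lem:regular} and the Cayley--Hamilton theorem, $\chi_x(x)$ vanishes on $H[g]$ whenever $g$ is regular at all the primes which occur in $x$. Corollary \ref{cor:density} shows that $\chi_x(x) = 0$ on $H$, and in particular on $V_p(f)$.

  It follows that every element of $\mathcal{J}$ is nilpotent on $V_p(f)$. A nil ideal kills every simple module, so any simple $\mathcal{R}$-submodule of $V_p(f)$ is a module over $\mathcal{R}/\mathcal{J} = \End(W_p(f))$. It is therefore isomorphic to $W_p(f)$, and by dimension it is all of $V_p(f)$. This gives an isomorphism $\psi$ satisfying (i). It is unique up to a scalar by Schur's lemma.

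 \subsection{Proof of (ii)}

  Fix a tower as in \S\ref{sect:tower}, and apply (i) to every $g$ occurring in $H$. For each $i$, we obtain an action $s \mapsto s^{(i)}$ of $\Gamma_{\widetilde F}$ on $H \otimes \overline{L}$, continuous at each level. On $H_U$, the elements $\Fr_\lambda^{(i)}$, for $\lambda$ good and prime to the level, act as partial Frobenii and so preserve $\Lambda_U$. By Chebotarev's theorem, the action is therefore defined over $L$ and preserves $\Lambda$.

  As $p$ is totally split, $\Gamma_{\Qp} \subset \Gamma_{\widetilde F}$. So the element $\Phi_\nu$ of Proposition \ref{prop:measure} gives an operator $\Phi_\nu^{(i)}$ on $H$ with bounded denominators. On each $W_p(g)$, this operator is $(\varphi^{(i)})_\nu$. Now consider
  \[ \Xi = (\varphi_i)_\nu - \Phi_\nu^{(i)}. \]
  By Proposition \ref{prop:bounded}, $p^c \Xi \Lambda \subset \Lambda'$ for some $c$. By Lemma \ref{lem:regular}, $\Xi$ vanishes on $H[g]$ whenever $P_p(g) \ne 0$. Hence $\Xi = 0$ by Corollary \ref{cor:density}. Restricting to $H[f]$ and letting $\nu$ vary, we obtain (ii).

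\section{Proof of Theorem \ref{thm:main}, IV: the partial filtrations}\label{sect:fil}

 \subsection{The filtered de Rham complex}\label{sect:DR}

  Let $\cM = \cM_{U^0}$, viewed over $\Zp$, and let $X$ be a smooth projective toroidal compactification of $\cM$. In this section a subscript $0$ denotes the special fibre. The de Rham bundles $\cH_j$ and their Hodge lines $\omega_j$ extend canonically to $X$. The Kodaira--Spencer maps give a decomposition
  \[ \Omega^1_X(\log) = \bigoplus_j \Omega_j, \qquad \Omega_j \cong \omega_j \otimes (\cH_j/\omega_j)^{-1}. \]
  Let $\DR = \cL_\mu \otimes \Omega^\bullet_X(\log)$. Placing $\omega_j$ and $\Omega_j$ in degree one defines a filtration $\Fil_j^\bullet$ of $\DR$ by subcomplexes. We put $\Fil_j^+ \DR = \Fil_j^{t_j + 1} \DR$. The hypercohomology of these complexes is unchanged if the cone decomposition is refined.

  The subspace $\Fil_j^+ \subset D_p(f)$ is the intersection of $D_p(f)$ with the image of $\HH^d(X, \Fil_j^+ \DR) \otimes L$. This agrees with the definition by BGG complexes in \cite[\S 3]{LZ}. Indeed, the Hodge-graded complex of $\DR$ is a tensor product of $d$ two-term complexes, and after inverting $p$ the $j$-th of these has cohomology only in the gradings $t_j$ and $t_j + k_j + 1$. So the inclusion of the BGG complex is a filtered quasi-isomorphism for each $\Fil_j^\bullet$.

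  Let $\phi_i$ now denote the partial Frobenius of $\cM_0$ at $\pp_i$. It extends to a map $X_0' \to X_0$ for a suitable smooth refinement $X' \to X$ \cite{Wu}. Over the formal ordinary locus, which contains the boundary, it has a canonical lift $\tilde\phi_i$, given by dividing by the canonical subgroup of $A[\pp_i]$.

 \subsection{Two local properties}

  The first property is proved in \cite[Corollary 2.4]{LZ} under slope hypotheses.

  \begin{proposition}\label{prop:stable}
   If $i \ne j$, then $\varphi_i$ preserves $\Fil_j^+ \subset D_p(f)$.
  \end{proposition}

  \begin{proof}
   Let $\mathfrak{P}$ be the completed logarithmic divided-power envelope of the graph $X_0' \to X' \times X$ of $\phi_i$, with projections $\pi_1, \pi_2$. The isogeny gives a horizontal map $\pi_2^* \cL_\mu \to \pi_1^* \cL_\mu$, and $\varphi_i$ is computed by the diagram
   \begin{equation}\label{eq:roof}
    R\Gamma(X, \DR) \xrightarrow{\ \pi_2^*\ } R\Gamma(\mathfrak{P}, \pi_1^* \cL_\mu \otimes \Omega^\bullet) \xleftarrow[\ \sim\ ]{\ \pi_1^*\ } R\Gamma(X', \DR).
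   \end{equation}
   We shall replace $\mathfrak{P}$ by smaller thickenings on which the $j$-th Hodge lines match.

   Consider the formal completion of $\cM \times \cM$ along the graph of $\phi_i$. By the Serre--Tate theorem, its fibre over a point $A$ of the first factor is the product, over $k$, of the deformation spaces of the groups $\phi_i(A)[\pp_k^\infty]$. Each of these is formally smooth of dimension one. For $k \ne i$, the isogeny identifies $\phi_i(A)[\pp_k^\infty]$ with the reduction of $A[\pp_k^\infty]$, so $A[\pp_k^\infty]$ is a distinguished deformation. Imposing this deformation for all $k \ne i$ defines a closed formal subscheme. Locally it is $\operatorname{Spf} R[[z]]$, where $\operatorname{Spf} R$ is open in the first factor and the graph is $p = z = 0$. Let $\mathfrak{Q}$ be its completed divided-power envelope along the graph.

   Let $\mathfrak{M}^{\ord}$ and $\mathfrak{X}'^{\,\ord}$ be the formal ordinary loci of $\cM$ and $X'$, embedded by the graph of $\tilde\phi_i$. The first of these factors through $\mathfrak{Q}$. We obtain a diagram
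   \[ \mathfrak{Q} \longleftarrow \mathfrak{M}^{\ord} \longrightarrow \mathfrak{X}'^{\,\ord} \]
   mapping to $\mathfrak{P}$. Its terms thicken the two open sets $\cM_0$ and $X_0'^{\,\ord}$, which cover $X_0'$, and their intersection. On each term, $\pi_1^*$ is a quasi-isomorphism of de Rham complexes: for $\mathfrak{Q}$ this is the divided-power Poincar\'e lemma in the variable $z$, and for the others it is trivial. By Mayer--Vietoris, we may replace the middle term of \eqref{eq:roof} by the homotopy fibre product of the cohomology complexes of these three terms.

   Filter each of the three de Rham complexes by placing $\pi_1^* \omega_j$ and $\pi_1^* \Omega_j$ in degree one. The Poincar\'e lemma shows that $\pi_1^*$ is a filtered quasi-isomorphism. On each term, the map $\pi_2^* \cH_j \to \pi_1^* \cH_j$ comes, away from the boundary, from an isomorphism of $\pp_j$-divisible groups. It is therefore an isomorphism respecting Hodge lines and connections. By functoriality of Kodaira--Spencer, $\pi_2^* \Omega_j$ and $\pi_1^* \Omega_j$ then have the same image in $\Omega^1$. So $\pi_2^*$ is also filtered, and $\varphi_i$ lifts to an endomorphism of $R\Gamma(X, \Fil_j^+ \DR)$.
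  \end{proof}

  \begin{proposition}\label{prop:unit}
   If $v_p(\alpha) = t_j$, then $\Fil_j^+ \cap D_p(f)^{\varphi_j = \alpha} = 0$.
  \end{proposition}

  \begin{proof}
   Twist so that $t_j = 0$. Other $t_i$ may become negative, but $\varphi_j$ remains integral, as it is invertible on $\cH_i$ for $i \ne j$. Put $Q = \DR / \Fil_j^+ \DR$, so that
   \[ Q^a = (\cH_j/\omega_j)^{k_j} \otimes \bigotimes_{i \ne j} \left(\operatorname{Sym}^{k_i} \cH_i \otimes (\det \cH_i)^{t_i}\right) \otimes \bigwedge\nolimits^a \Big( \bigoplus_{i \ne j} \Omega_i \Big). \]
   We have a map $\mathrm{pr} : R\Gamma(X, \DR) \to R\Gamma(X, Q)$ of perfect complexes over $\Zp$. It suffices to prove that $\mathrm{pr}$ is injective on the unit-root part of cohomology for $\varphi_j$.

   Modulo $p$, the operator $\varphi_j$ is pullback by $\phi_j$, which kills $\omega_j$ and $\Omega_j$. So it factors as $\beta \circ \mathrm{pr}$ for a map $\beta : R\Gamma(X_0, Q) \to R\Gamma(X_0, \DR)$, and $\mathrm{pr} \circ \beta$ is pullback by $\phi_j$ on $Q/p$.

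   We lift $\mathrm{pr} \circ \beta$ to characteristic zero by a Hecke operator, as is done in higher Hida theory \cite{BP, Gro}. Let $X' \xleftarrow{\pi_1} Z \xrightarrow{\pi_2} X$ be the compactified Hecke correspondence of Iwahori level $\pp_j$, with cone decompositions chosen so that $\pi_1$ is finite. Here $\pi_1(A, C) = A$ and $\pi_2(A, C) = A/C$. The universal isogeny induces a map on $\cH_j/\omega_j$, and filtered isomorphisms on $\cH_i$ for $i \ne j$. So it gives maps $\pi_2^* Q^a \to \pi_1^* Q^a$. Composing with the trace of $\pi_1$ on functions, we obtain a map $\pi_{1*} \pi_2^{-1} Q \to Q$ on the \'etale site, where $\pi_{1*}$ is exact. It commutes with the differentials, as can be checked on the generic fibre. Let $\mathsf{T}$ be the resulting endomorphism of $R\Gamma(X, Q)$.

   Over the dense open set $\cM_0^{\ord}$, the scheme $Z_0$ is the disjoint union of the graph of $\phi_j$ and a purely inseparable cover of degree $p$. The trace vanishes on the latter. Hence the trace modulo $p$ is restriction to the graph of $\phi_j$, on all of $X_0'$. This shows that $\mathsf{T} \equiv \mathrm{pr} \circ \beta$ modulo $p$.

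   Let $e_\varphi = \lim \varphi_j^{n!}$ and $e_{\mathsf{T}} = \lim \mathsf{T}^{n!}$. On cohomology modulo $p$, the map $\mathrm{pr}$ identifies the part where $\beta \circ \mathrm{pr}$ is invertible with the part where $\mathrm{pr} \circ \beta$ is invertible. So
   \[ e_{\mathsf{T}} \circ \mathrm{pr} : e_\varphi R\Gamma(X, \DR) \longrightarrow e_{\mathsf{T}} R\Gamma(X, Q) \]
   is a map of perfect complexes which is an isomorphism modulo $p$. It is an isomorphism by Nakayama's lemma, and the required injectivity follows.
  \end{proof}

 \subsection{Conclusion}

  Use $\psi_p$ to identify $D = D_p(f)$ with $\bigotimes_i D_i$, where $D_i = D_{\pp_i}(f)$. This respects the total Hodge filtration and, by (ii), the partial Frobenii. Let $e_i$ span $\Fil^{t_i + 1} D_i$, and put $G_i = \Fil_{(i)}^{t_i + 1}$. We have to show that $G_j = \Fil_j^+$ for each $j$. Both spaces have dimension $2^{d - 1}$.

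  Let $J$ be the set of $i$ for which $e_i$ is an eigenvector of $\varphi$. For $i \notin J$, the vectors $e_i$ and $\varphi e_i$ span $D_i$. For $i \in J$, the discussion after Definition \ref{def:critical} gives an eigenvector $u_i \in D_i$ whose eigenvalue $\alpha_i$ has valuation $t_i$. Put $E_i = D^{\varphi_i = \alpha_i}$. By Proposition \ref{prop:unit},
  \[ D = \Fil_i^+ \oplus\, E_i \qquad (i \in J). \]

  For distinct $i, j \in J$, the $j$-th decomposition is stable under $\varphi_i$, by Proposition \ref{prop:stable}. So $E_i = (E_i \cap \Fil_j^+) \oplus (E_i \cap E_j)$. It follows that each of the four intersections of $\Fil_i^+$ or $E_i$ with $\Fil_j^+$ or $E_j$ has dimension $2^{d - 2}$. The projectors of the two decompositions therefore commute, and
  \[ D = \bigoplus_{S \subseteq J} X_S, \qquad X_S = \Fil^S \cap \bigcap_{i \in J - S} E_i. \]
  For $S \subseteq J$ we have $\Fil^S = \bigoplus_{S \subseteq S' \subseteq J} X_{S'}$. Hence every $X_S$ has dimension $2^{d - |J|}$.

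  For $S \subseteq J$, let $\overline{S}$ be the complement of $J - S$ in $\{1, \dots, d\}$. Define
  \[ D_S = \bigotimes_{i \in S} L e_i \otimes \bigotimes_{i \in J - S} L u_i \otimes \bigotimes_{i \notin J} D_i, \qquad x_S = \bigotimes_{i \in \overline{S}} e_i \otimes \bigotimes_{i \in J - S} u_i \in D_S. \]

  \begin{lemma}
   For every $S \subseteq J$, we have $x_S \in \Fil^{\overline{S}}$ and $X_S = D_S$.
  \end{lemma}

  \begin{proof}
   We argue by descending induction on $S$. Let $\Pi$ be the projector onto $\bigcap_{i \in J - S} E_i$ which is a polynomial in the $\varphi_i$ for $i \in J - S$. It preserves $\Fil^{\overline{S}}$, by Proposition \ref{prop:stable}. It is the identity on $X_S$, and it kills $X_{S'} = D_{S'}$ for $S \subsetneq S' \subseteq J$. So its kernel on $\Fil^S$ is $\sum_{i \in J - S} \Fil^{S \cup \{i\}}$. By distributivity, its kernel on $\Fil^{\overline{S}}$ is $\sum_{i \notin \overline{S}} \Fil^{\overline{S} \cup \{i\}}$. This is a proper subspace, as $\Gr^{\overline{S}} \ne 0$.

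   Hence there is a non-zero vector $x \in \Fil^{\overline{S}} \cap \bigcap_{i \in J - S} E_i$. It lies in step $\sum_i t_i + \sum_{i \in \overline{S}} (k_i + 1)$ of the total Hodge filtration. In the tensor product, this step meets $\bigcap_{i \in J - S} E_i$ in the line $L x_S$. Thus $x_S \in \Fil^{\overline{S}}$, and in particular $x_S \in X_S$. The operators $\varphi_i$ for $i \notin J$ preserve $X_S$, and they generate $D_S$ from $x_S$. So $D_S \subseteq X_S$, and the dimensions agree.
  \end{proof}

  Finally, fix $j$. The space $G_j$ is the sum of the $G_j \cap D_S$ over those $S \subseteq J$ with $j \in \overline{S}$. For such an $S$, the lemma gives $x_S \in \Fil_j^+$. The space $G_j \cap D_S$ is generated from $x_S$ by the $\varphi_i$ with $i \notin J \cup \{j\}$, and these preserve $\Fil_j^+$. Hence $G_j \subseteq \Fil_j^+$, and equality holds by dimension. This proves (iii), and with it Theorem \ref{thm:main}. \qed

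\begin{thebibliography}{DHKZ}

\bibitem[Bei]{Bei} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. \textbf{1} (2013).

\bibitem[Ber]{Ber} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004).

\bibitem[BLR]{BLR} N.~Boston, H.~W.~Lenstra and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris S\'er. I \textbf{312} (1991).

\bibitem[BP]{BP} G.~Boxer and V.~Pilloni, \emph{Higher Hida and Coleman theories on the modular curve}, \'Epijournal G\'eom. Alg\'ebrique \textbf{6} (2022).

\bibitem[BL]{BL} J.-L.~Brylinski and J.-P.~Labesse, \emph{Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{17} (1984).

\bibitem[CT]{CT} A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. \textbf{159} (2023).

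\bibitem[Car]{Car} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[Gro]{Gro} G.~Grossi, \emph{Higher Hida theory for Hilbert modular varieties in the totally split case}, arXiv:2106.05666.

\bibitem[Har]{Har} G.~Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. \textbf{89} (1987).

\bibitem[Jia]{Jia} Y.~Jiang, \emph{Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.

\bibitem[JP]{JP} Y.~Jiang and L.~Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.

\bibitem[Lan]{Lan} K.-W.~Lan, \emph{Toroidal compactifications of PEL-type Kuga families}, Algebra Number Theory \textbf{6} (2012).

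\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{The plectic conjecture over local fields}, arXiv:2208.09962.

\bibitem[Liu]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007).

\bibitem[LZ]{LZ} D.~Loeffler and S.~L.~Zerbes, \emph{Plectic structures in $p$-adic de Rham cohomology}, J. Number Theory \textbf{270} (2025), 238--259. Numbering as in arXiv:2211.12078.

\bibitem[Nek]{Nek} J.~Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[NS]{NS} J.~Nekov\'a\v{r} and A.~J.~Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. \textbf{664} (2016).

\bibitem[NT]{NT} J.~Newton and J.~A.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023). Numbering as in arXiv:1912.11265.

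\bibitem[Niz]{Niz} W.~Nizio{\l}, \emph{On uniqueness of $p$-adic period morphisms, II}, Compos. Math. \textbf{156} (2020).

\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Ski]{Ski} C.~Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. \textbf{14} (2009).

\bibitem[Tay]{Tay} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. \textbf{98} (1989).

\bibitem[TW]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995).

\bibitem[TX]{TX} Y.~Tian and L.~Xiao, \emph{$p$-adic cohomology and classicality of overconvergent Hilbert modular forms}, Ast\'erisque \textbf{382} (2016).

\bibitem[Wil]{Wil} A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. \textbf{94} (1988).

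\bibitem[Wu]{Wu} Z.~Wu, \emph{The plectic weight filtration on cohomology of Shimura varieties and partial Frobenius}, Forum Math. Sigma \textbf{9} (2021).

\end{thebibliography}

\end{document}
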